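\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\G}{\mathbb G}\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}\newcommand{\hh}{\tfrac h2}
\newcommand{\ov}{\overline}\newcommand{\un}{\underline}
\DeclareMathOperator{\im}{Im}\DeclareMathOperator*{\Res}{Res}

\title{A Kyiv Formula for the Elliptic Painlev\'e\\ and Garnier Systems from Interpolation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
An interpolation problem with infinitely many nodes yields explicit convergent series which solve the elliptic Garnier system and contain the full number of integration constants. The tau function is a Fourier series of self-dual elliptic genera of six-dimensional strings. For the elliptic Painlev\'e equation these are the E-strings. In this case we prove all the bilinear relations of type $E_8$, and the $W(E_8)$-invariance of the self-dual elliptic genus for any number of strings.
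\end{abstract}

\section{Introduction}

The generic tau function of Painlev\'e VI is a Fourier series of self-dual instanton partition functions \cite{GIL,ILT}. This ``Kyiv formula'' has been extended to several $q$-Painlev\'e equations (see \cite{Gav,JNS} and the references in \cite{KW}). Our purpose is to establish it at the top of the hierarchy, for the elliptic Painlev\'e equation \cite{ORG,Sakai} and for Yamada's elliptic Garnier system \cite{Y} in any number of variables. In the Painlev\'e case the tau function is, up to a constant factor,
\begin{equation}\label{kyiv}
\sum_{l\in\Z+\frac12}e^{\pi i\varpi l^2+2\pi il(\zeta+\frac12)}\,Z\big(Qe^{2\pi ilh}\big),\qquad \zeta=\zeta_0-\frac{(m|m)}{2h}.
\end{equation}
Here $\varpi$ is the modulus, $h$ is the step, $m\in\C^8$ are the parameters, and $Q,\zeta_0$ are the integration constants. The series $Z(Q)=\sum_kQ^kZ_k(m)$ generates the elliptic genera of $k$ E-strings at $\epsilon_1=-\epsilon_2=h$. We evaluate $Z_k$ as a finite sum over quadruples of strict partitions.

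The explicit solutions in \cite{KMNOY,Noumi} are of hypergeometric type and require a constraint on the parameters, as does the finite interpolation problem of \cite{Y}. Another form of the elliptic Garnier system is given in \cite{OR}, and Rains \cite{Rains} describes solutions implicitly by a Riemann--Hilbert correspondence. The relation to E-strings goes back to \cite{MY}. Kim and Wang \cite{KW} recently proposed Fourier series for the elliptic tau function, and tested the bilinear relations against instanton expansions. The relation between the Garnier system and $Sp(r)$ theories was observed in \cite{CLW}. The elliptic genera were defined by residue integrals in \cite{KKL,KKLPV}. Their $E_8$ symmetry was predicted in \cite{KKLPV} and checked there for small $k$. A different, conjectural evaluation of the five-dimensional self-dual integrals is in \cite{NZ}. Our construction combines the Casorati determinant method of \cite{Y} with residue conditions of Borodin's type \cite{Bor}, soliton sums on an elliptic background as in \cite{NA}, and the charged partitions of \cite{NO}.

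Section~\ref{s2} introduces the interpolation problem and its Fourier series. Section~\ref{s3} shows that it solves the Garnier system (Theorem~\ref{th:formal}). In Section~\ref{s4} we prove convergence for all times, and show that the solutions fill a set of positive measure in the phase space, which contains an open set in the Painlev\'e case (Theorems~\ref{th:conv} and~\ref{th:gen}). Section~\ref{s5} treats the $E_8$ structure (Theorem~\ref{th:E8}). Section~\ref{s6} identifies the coefficients with the elliptic genera (Theorem~\ref{th:genus}). Convergence is proved under a Diophantine condition and for small $Q$; we do not claim that every solution is reached.

\section{Set up of the infinite interpolation problem}\label{s2}

Let $\Lambda=\Z+\Z\varpi$ with $\im\varpi>0$, and let $[z]=\vartheta_1(z)/\vartheta_1'(0)$ be the odd theta function with zero set $\Lambda$. We write $[x\pm y]=[x+y][x-y]$. If $\eta\colon\C\to\C$ is the $\R$-linear map with $\eta(1)=0$ and $\eta(\varpi)=-2\pi i$, then
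\[
[z+\Omega]=\pm e^{\eta(\Omega)(z+\Omega/2)}[z],\qquad\Omega\in\Lambda .
\]
An entire function has \emph{type} $(d,\sigma)$ if it has the same multipliers as $[z]^{d-1}[z-\sigma]$. Such functions form a space of dimension $d$. A nonzero one has $d$ zeros modulo $\Lambda$, with sum $\sigma$.

Fix $r\ge0$, $h\in\C$ and $m\in\C^{2r+8}$, and put $U(z)=\prod_i[m_i-z]$. The time evolution $T$ is denoted by an overline and its inverse by an underline, with $\ov m_i=m_i+\hh$. The unknowns of the elliptic Garnier system are an even function $F$ of type $(2r+2,0)$ and a function $G$ of type $\big(r+2,\frac12(h+\sum m_i)\big)$. The equations are
\begin{gather}
G(z)\ \text{ divides }\ [2z][2z+h]F(z)\ov F(z+\hh)-Q\,U(z)G(-z)G(-z-h),\label{g1}\\
F(z)\ \text{ divides }\ U(-z)G(z)\un G(z-\hh)-U(z)G(-z)\un G(-z-\hh).\label{g2}
\end{gather}
The constant $Q\ne0$ only affects the normalization of $\ov F$, and the phase space is the space $\mathbb P^{r+1}\times\mathbb P^{r+1}$ of pairs $(F,G)$ up to scalars. These are the equations of \cite[Proposition~4.1]{Y} with $N=r+3$, $p=e^{2\pi i\varpi}$ and $q=e^{2\pi ih}$. The variable used there is $\sqrt k\,e^{2\pi iz}$, and the parameters $a_i,b_i$ used there are the numbers $\sqrt k\,e^{2\pi im_i}$. The case $r=0$ is the elliptic Painlev\'e equation.

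We treat the four Jacobi theta functions at once. For $\omega\in\frac12\Lambda$ put
\[
\theta_\omega(u)=e^{-\eta(\omega)(u+\omega/2)}[u+\omega].
\]
Adding a period to $\omega$ multiplies $\theta_\omega$ by a fourth root of unity. For the representatives $\omega=0,\frac12,\frac{1+\varpi}2,\frac\varpi2$ we get $\vartheta_j/\vartheta_1'(0)$, $j=1,2,3,4$, up to eighth roots of unity. The first of these is odd and the others are even. Using these representatives we extend the bracket to the group
\[
\G=\big(\tfrac12\Lambda/\Lambda\big)\times\C,\qquad [(\omega,u)]=\theta_\omega(u).
\]
We identify $\C$ with $\{0\}\times\C$. Thus $-(\omega,u)=(\omega,-u)$ and $2(\omega,u)=2u\in\C$. The letter $o$ denotes any of the four points $(\omega,0)$. Two points of $\G$ are \emph{equivalent} if they have the same image $\omega+u$ in $\C/\Lambda$.

The $2r+2$ integration constants are $a\in\C^r$, $s\in(\C^*)^r$, $\zeta\in\C$ and $Q$. We always assume that
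\begin{equation}\label{nonres}
jh\ (j\neq0),\qquad 2a_b+jh,\qquad a_b\pm a_c+jh\ (b\ne c),\qquad j\in\Z,
\end{equation}
are not in $\Lambda$, and that $m_i\pm a_b\notin\Lambda+h\Z$. For $z\in\G$ put
\[
f(z)=\frac{\prod_i[m_i+z]}{\prod_b[a_b+z]^2},\qquad
\rho(z)=\frac{Q\,f(-z)}{[2z][2z+h]},\qquad H(z)=\rho(z)\rho(-z),
\]
and let $H_b=\lim_{z\to a_b}(z-a_b)^2H(z)$.

The set $X\subset\G$ of \emph{nodes} has two parts. Each node $x$ has a degree $|x|$ and a weight $w(x)=[2x]v(x)$. The nodes of the first kind are $x=o+j\hh$ with $j\ge1$. They have $|x|=j$ and
\begin{equation}\label{w1}
v(x)=\frac{Q^j}2\prod_{l=1}^j\frac{f\big(x-(l-\frac12)h\big)}{[lh]^2}.
\end{equation}
The nodes of the second kind are $x=\pm a_b+j\hh$ with $j\ge1$ odd. They have $|x|=j$, and their weights are the products determined by
\begin{equation}\label{w2}
\begin{gathered}
w(a_b+\hh)=Qs_b,\qquad w(a_b+\hh)\,w(-a_b+\hh)=-H_b,\\
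w(z+\hh)=H(z)\,w(z-\hh).
\end{gathered}
\end{equation}
For a finite set $S\subset X$ put
\[
V_S=\prod_{x\in S}v(x)\prod_{\{x,y\}\subset S}\frac{[x-y]^2}{[x+y]^2},\qquad
\sigma_S=2\sum_{x\in S}x\in\C,\qquad \deg S=\sum_{x\in S}|x|.
\]
The \emph{tau function} and the \emph{interpolant} are
\begin{equation}\label{taupsi}
\tau=\sum_S[\zeta+\sigma_S]\,V_S,\qquad
\psi(z)=\sum_S[\zeta+\sigma_S-z]\,V_S\prod_{x\in S}\frac{[z+x]}{[z-x]}.
\end{equation}
Until Section~\ref{s4}, $Q$ is a formal variable. We also allow $s_b$ to be a nonzero multiple of an integer power of $Q$. The sums are then Laurent series in $Q$ with finitely many terms in each order.

\begin{Lemma}\label{lem:int}
The coefficients of $\psi$ have only simple poles, at points equivalent to nodes, and $\psi$ solves the interpolation problem
\begin{equation}\label{int}
\Res_{z=x}\psi(z)=w(x)\,\psi(-x),\qquad x\in X.
\end{equation}
\end{Lemma}

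\begin{proof}
By the assumption on \eqref{nonres}, the points of $X\sqcup-X$ are pairwise inequivalent. Only sets containing $x$ contribute to the left side, and only sets not containing $x$ contribute to the right side. For $x\notin S$, the residue of the term $S\cup\{x\}$ is
\[
[2x]v(x)\,[\zeta+\sigma_S+x]\,V_S\prod_{y\in S}\frac{[x-y]}{[x+y]}.
\]
This is $w(x)$ times the term $S$ of $\psi(-x)$.
\end{proof}

The \emph{charge} $n\in\Z^r$ of $S$ is defined as follows: $n_b$ is the number of nodes $a_b+j\hh$ in $S$ minus the number of nodes $-a_b+j\hh$ in $S$. Let $S_n$ be the set of charge $n$ and least degree, which is $(n|n)$. Define $C_n$ and $Z_k$ by
\begin{equation}\label{Zk}
V_{S_n}=s^nQ^{(n|n)}C_n(a,m),\qquad
\sum_{\substack{S\text{ of charge }0\\ \deg S=k}}V_S=Q^kZ_k(a,m).
\end{equation}
They do not depend on $s,\zeta,Q$. For $r=0$, a set $S$ is a quadruple of strict partitions.

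\begin{Proposition}\label{pr:fourier}
We have
\[
\tau=\sum_{n\in\Z^r}s^nQ^{(n|n)}C_n(a,m)\sum_{k\ge0}Q^kZ_k(a+hn,m)\,\big[\zeta+2(a|n)+h(n|n)+kh\big].
\]
\end{Proposition}

\begin{proof}
Put $x_0=a_b+\hh$, and let a prime denote the shift $a_b\mapsto a_b+h$. Then $X'$ is obtained from $X$ by replacing $x_0$ with $-x_0$. Put $d(z)=[z-x_0]^2/[z+x_0]^2$, so that
\[
d(-z)=1/d(z),\qquad H'(z)=H(z)\,d(z+\hh)/d(z-\hh).
\]
We claim that $v'(x)=v(x)d(x)$ and $v'(-x_0)=1/v(x_0)$ are the weights of $X'$ for some $s'$. In \eqref{w1} the ratio $v'/v$ telescopes to $d$. The rules \eqref{w2} that do not involve $-x_0$ follow from the last display. The two remaining rules follow from
\begin{gather*}
w'(-x_0)=-[2x_0]^2/w(x_0),\qquad H'_b=[2x_0]^2H(a_b+h)\,d(x_0+h),\\
H'(-a_b)=H_b\,d(h-x_0)/[2x_0]^2 .
\end{gather*}

Now let $S'=S\setminus\{x_0\}$ if $x_0\in S$, and $S'=S\cup\{-x_0\}$ otherwise. This bijection lowers $n_b$ by one and preserves the sets of least degree. It satisfies $V_S=v(x_0)V'_{S'}$ and $\sigma_S=2x_0+\sigma_{S'}$. Hence it preserves $V_S/V_{S_n}$ and $\sigma_S-\sigma_{S_n}$. Iterating it or its inverse, we reach charge $0$ at the parameter $a+hn$. In charge $0$ we have $\sigma_S=h\deg S$. Finally, $\sigma_{S_n}=2(a|n)+h(n|n)$.
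\end{proof}

Expanding the last bracket in its Fourier series gives one more summation, over $l\in\Z+\frac12$, in which $Q^k$ becomes $(Qe^{2\pi ilh})^k$. For $r=0$ the result is \eqref{kyiv}.

\section{Derivation of the evolution equations}\label{s3}

We let $T$ act on the integration constants by
\begin{equation}\label{T}
\ov a_b=a_b+\hh,\quad \ov s_b=\rho(-a_b-h)s_b,\quad
\ov\zeta=\zeta+\sum_ba_b-\frac12\sum_im_i-h,\quad \ov Q=Q .
\end{equation}
Then $\ov f(z)=f(z+\hh)$ and $\ov H(z+\hh)=\rho(z)\rho(-z-h)$.

\begin{Lemma}\label{lem:w}
We have
\begin{gather}
w(x+\hh)=\rho(x)\ov w(x)\quad(x\in\ov X),\qquad
\ov w(x+\hh)=\rho(-x-\hh)w(x)\quad(x\in X),\label{W1}\\
w(o+\hh)=\Res_{z=o}\rho(z),\qquad \ov w(o+\hh)=-\Res_{z=o-h/2}\rho(z),\label{W2}\\
w(a_b+\hh)\,\ov w(-a_b)=-\lim_{z\to a_b}(z-a_b)^2\rho(z).\label{W3}
\end{gather}
In particular, $w(x+h)=H(x+\hh)w(x)$ for every node $x$.
\end{Lemma}

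\begin{proof}
For nodes of the first kind, \eqref{W1} and \eqref{W2} are read off from \eqref{w1}. The second relation in \eqref{W1} at $x=a_b+\hh$ is the definition of $\ov s_b$. Together with $\ov w(a_b+h)\ov w(-a_b)=-\ov H_b$ it gives \eqref{W3}. Comparing \eqref{W3} with \eqref{w2} gives the first relation at $x=-a_b$. By the recursions for $w$ and $\ov w$, either relation in \eqref{W1} at $x$ implies the other one at $x+\hh$.
\end{proof}

Put $P(z)=\prod_b[a_b-z]$ and define the Casorati determinants
\begin{align*}
\cF(z)&=\psi(z+\hh)\psi(-z+\hh)-H(z)\psi(z-\hh)\psi(-z-\hh),\\
\cG(z)&=\psi(z+\hh)\ov\psi(-z)-\rho(z)\psi(-z-\hh)\ov\psi(z).
\end{align*}

\begin{Lemma}\label{lem:FG}
The coefficients of
\begin{equation}\label{FG}
F(z)=P(z)P(-z)\cF(z),\qquad G(z)=P(z)\cG(z),\qquad z\in\C,
\end{equation}
are entire, of types $(2r+2,0)$ and $\big(r+2,\frac12(h+\sum m_i)\big)$ respectively. Moreover $F$ is even.
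\end{Lemma}

\begin{proof}
(i) For every $\omega\in\frac12\Lambda$ the definition of $\theta_\omega$ gives
\[
\psi(\omega+u)=c_\omega e^{\eta(\omega)(u-\zeta+\omega/2)}\psi\big((\omega,u)\big),\qquad
\rho(\omega+u)=e^{2\eta(\omega)(\ov\zeta-\zeta)}\rho\big((\omega,u)\big),
\]
where $c_\omega$ depends only on $\omega$. So when $z=(\omega,u)$ is replaced by $\omega+u\in\C$, the two terms of $\cG$ acquire the same nowhere vanishing factor. The same holds for $\cF$. Taking $\omega\in\Lambda$, we find that $\cF$ has the multipliers of $[z]^2$ and $\cG$ has those of $[z+\hh-\zeta][z+\ov\zeta]$. This gives the types. It also follows that regularity need only be tested at one point of each equivalence class.

(ii) The possible poles of $\cG$ fall into five disjoint cases:
\[
z\in\ov X,\qquad z\in-X-\hh,\qquad z=o,\qquad z=o-\hh,\qquad z=a_b .
\]
In the first four cases both terms have simple poles. By \eqref{int}, the residue at $x\in\ov X$ is
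\[
\big(w(x+\hh)-\rho(x)\ov w(x)\big)\psi(-x-\hh)\ov\psi(-x).
\]
In the same way, the residues in the next three cases are multiples of
\[
\ov w(x+\hh)-\rho(-x-\hh)w(x),\qquad w(o+\hh)-\Res_{o}\rho,\qquad \ov w(o+\hh)+\Res_{o-h/2}\rho .
\]
All of them vanish by Lemma~\ref{lem:w}. At $z=a_b$ the double poles cancel by \eqref{W3}, and $P$ removes the remaining simple pole.

(iii) Since $\cF$ is even, it suffices to consider $z\in X+\hh$ and $z=o+\hh,\,o,\,a_b$. The simple poles in the first two cases cancel because
\[
w(x+h)=H(x+\hh)w(x),\qquad w(o+h)=\rho(o+\hh)\ov w(o+\hh)=\Res_{o+h/2}H .
\]
At $o$ the double poles cancel by \eqref{W2}, and evenness excludes a simple pole. At $a_b$ the double poles cancel by \eqref{w2}, and $P$ removes the simple pole.
\end{proof}

Let $\tau_i^\pm$ denote $\tau$ after the substitution
\[
m_i\mapsto m_i\pm h,\qquad\zeta\mapsto\zeta-z,\qquad s_b\mapsto s_b\frac{[z+a_b+\hh]}{[z-a_b-\hh]},\qquad\text{where } z=\hh\pm m_i .
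\]

\begin{Theorem}\label{th:formal}
The series \eqref{FG}, evolving by \eqref{T}, solve the elliptic Garnier system \eqref{g1}, \eqref{g2}. They are expressed through the tau function by
\begin{equation}\label{FGtau}
F(m_i)=P(m_i)P(-m_i)\,\tau_i^+\tau_i^-,\qquad G(m_i)=P(m_i)\,\tau_i^+\,\ov{\tau_i^-}.
\end{equation}
\end{Theorem}

\begin{proof}
(i) Consider the vectors
\begin{gather*}
A=\big(\psi(z+\hh),\ \rho(z)\psi(-z-\hh)\big),\qquad B=\big(\rho(-z)\psi(z-\hh),\ \psi(-z+\hh)\big),\\
C=\big(\ov\psi(z),\ \ov\psi(-z)\big),\qquad D=\big(\ov\psi(z+h),\ \rho(z)\rho(-z-h)\ov\psi(-z-h)\big),\\
E=\big(f(z)\un\psi(z),\ f(-z)\un\psi(-z)\big).
\end{gather*}
Their determinants are
\begin{gather*}
|A,B|=\cF(z),\qquad |A,C|=\cG(z),\qquad |C,B|=\cG(-z),\\
|D,C|=\ov\cF(z+\hh),\qquad |D,A|=\rho(z)\cG(-z-h),\\
|E,B|=f(z)\un\cG(z-\hh),\qquad |A,E|=f(-z)\un\cG(-z-\hh).
\end{gather*}
The linear dependences among $A,B,C$ and among $A,C,D$ are the contiguous relations for $\psi$. The Pl\"ucker relations give
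\begin{gather*}
\cF(z)\ov\cF(z+\hh)-\rho(z)\cG(-z)\cG(-z-h)=\cG(z)\,|D,B|,\\
f(z)\cG(z)\un\cG(z-\hh)-f(-z)\cG(-z)\un\cG(-z-\hh)=\cF(z)\,|E,C|.
\end{gather*}
Therefore the expressions in \eqref{g1} and \eqref{g2} are $GK_1$ and $FK_2$, where
\[
K_1=[2z][2z+h]P(z)P(-z)P(-z-h)\,|D,B|,\qquad K_2=P(z)P(-z)\,|E,C|.
\]

(ii) We show that $K_1$ and $K_2$ have entire coefficients. Their poles have bounded order and lie in a countable set independent of $(\zeta,s)$. Let $z_0$ be a point of this set. The product $GK_1$ is entire by Lemma~\ref{lem:FG}. So if $G(z_0)\ne0$ in the field $\C((Q))$, then $K_1$ is regular at $z_0$. The same applies to $F$ and $K_2$. For $s\in(\C^*)^r$ we have
\begin{equation}\label{lead}
F|_{Q=0}=P(z)P(-z)[\zeta-\hh\pm z],\qquad G|_{Q=0}=[\zeta-\hh-z]\,P(z)\ov\psi_0(-z).
\end{equation}
Here $\ov\psi_0=\ov\psi|_{Q=0}$ is the sum over the subsets of $\{-a_1,\dots,-a_r\}$, and $\ov w(-a_b)$ is a nonzero multiple of $1/s_b$.

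It follows that $F(z_0)$ and $G(z_0)$ do not vanish identically in $(\zeta,s)$. Indeed, for $F$ use the coefficient of $Qs_b$ if $z_0\equiv\pm a_b$, and for $G$ use the coefficient of $Q^0s_b^{-1}$ if $z_0\equiv a_b$. In all other cases use the term free of $Q$ and $s$. Hence the polar parts at $z_0$ vanish for generic $(\zeta,s)$, and by continuity for all $(\zeta,s)$.

(iii) For $z=\hh\pm m_i$ put $d(x)=[z+x]/[z-x]$. The substitution $m_i\mapsto m_i\pm h$ multiplies \eqref{w1} by $d(x)$, and multiplies $H(x)$ by $d(x+\hh)/d(x-\hh)$. Thus $\psi(\hh\pm m_i)=\tau_i^\pm$. Since $\rho(m_i)=0$, we get \eqref{FGtau} for generic $m$, and then by continuity for all $m$.
\end{proof}

\section{Convergence and generality of the solutions}\label{s4}

Let $\|z\|$ be the distance from $z$ to $\Lambda$. We call $(h,a)$ \emph{Diophantine} if, for some $\gamma,A>0$, all the numbers \eqref{nonres} have distance at least $\gamma(1+|j|)^{-A}$ from $\Lambda$. We call $h$ Diophantine if this holds for the numbers $jh$. Almost every $h$ is Diophantine, and for each such $h$ the pair $(h,a)$ is Diophantine for almost every $a$. Likewise, almost every $z$ satisfies bounds of the same form for $\|2z+jh\|$ and $\|z\pm a_b+j\hh\|$. We call such $z$ \emph{good}. Put
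\[
\kappa=|Q|\exp\frac{\pi}{\im\varpi}\Big(2\im\zeta\,\im h+\sum_i(\im m_i)^2-2\sum_b(\im a_b)^2\Big).
\]
This quantity is invariant under $T$, and under the substitutions defining $\tau_i^\pm$.

\begin{Lemma}\label{lem:est}
Let $(h,a)$ be Diophantine and $z$ good. There is a constant $C$, depending only on $\varpi,h,r$, such that the absolute values of the terms of degree $k\ge2$ in \eqref{taupsi} add up to at most
\[
(C\kappa)^k\exp O\big(\sqrt k\log k\big).
\]
The implied constant is uniform for fixed $\gamma,A$ and bounded $m,a,\zeta,s^{\pm1},z$. Only the Diophantine inequalities with $j=O(k)$ are used.
\end{Lemma}

\begin{proof}
There are at most $2r+4$ nodes of each degree. So a set $S$ of degree $k$ has $O(\sqrt k)$ elements, there are $e^{O(\sqrt k)}$ such sets, and each term contains $O(k)$ brackets. For $x=(\omega,u)$ put $g(x)=\pi(\im u)^2/\im\varpi$. Then $|[x]|$ is comparable to $e^{g(x)}\|\omega+u\|$, with constants depending only on $\varpi$. We estimate the two kinds of factors separately.

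(i) In a term of $\psi$, the exponents $g$ of all factors other than $\prod w(x)$ add up to $g(\zeta-z)+2\pi\im\zeta\,\im\sigma_S/\im\varpi$. For $\tau$ the same holds with $z=0$. The exponents in $H$ add up to the constant $2\sum g(m_i)-4\sum g(a_b)-2g(h)$. Now use $\sigma_S=kh+O(\sqrt k)$ and the recursion $w(x+h)=H(x+\hh)w(x)$. The exponential factors, together with the powers of $Q$ and $s$, then contribute at most $\kappa^ke^{O(\sqrt k)}$.

(ii) The distances in the numerator are bounded. For the denominator, let $\delta_j=\|c+j\hh\|>0$, where $j$ runs over a subset of $\Z\cap[-M,M]$. If $\delta_j,\delta_l<e^{-t}$ and $j\neq l$, then $\|(j-l)h\|<4e^{-t}$. Hence $|j-l|\ge c_0e^{t/A_0}$, with $c_0,A_0$ depending only on $h$ and $\varpi$. So at most $1+2Mc_0^{-1}e^{-t/A_0}$ of the $\delta_j$ are less than $e^{-t}$. Integration in $t$ gives
\begin{equation}\label{small}
\sum_j\log^+\delta_j^{-1}\le 2A_0c_0^{-1}M+\max_j\log^+\delta_j^{-1}.
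\end{equation}
Assign to a node $x\in S$ the denominators of $v(x)$, the factor $[z-x]$, and the factors $[x+y]$ with $|y|\le|x|$. They form a bounded number of such families, with $M=O(|x|)$. In each family the maximum in \eqref{small} is $O(\log k)$. Summation over $x\in S$ completes the proof.
\end{proof}

\begin{Theorem}\label{th:conv}
Let $(h,a)$ be Diophantine and $0<\kappa<1/C$. Then $T^t\tau$, $T^tF$ and $T^tG$ converge for every $t\in\Z$, and give a solution of \eqref{g1}, \eqref{g2} and \eqref{FGtau}. For $(\zeta,s,Q)$ outside countably many analytic hypersurfaces, none of the functions $T^tF$, $T^tG$ is identically zero.
\end{Theorem}

\begin{proof}
The hypotheses are invariant under $T$. By Lemma~\ref{lem:est}, the series $F,G,K_1,K_2$ converge absolutely at almost every $z$, at each time. In particular their sums do not depend on how the terms are grouped into powers of $Q$. Each series has its coefficients in a finite-dimensional space of theta functions, on which evaluations at finitely many good points are coordinates. So the series converge locally uniformly in $z$, and the identities of Theorem~\ref{th:formal} hold for the sums.

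The sums are holomorphic in $(\zeta,s,Q)$ on the connected domain $0<\kappa<1/C$, and $T$ maps this domain biholomorphically onto the corresponding domain at the next time. The last assertion therefore follows from \eqref{lead}.
\end{proof}

\begin{Theorem}\label{th:gen}
Let $h$ be Diophantine and $m$ arbitrary. The initial values $(F,G)$ of the solutions in Theorem~\ref{th:conv} form a set of positive Lebesgue measure in $\mathbb P^{r+1}\times\mathbb P^{r+1}$. This set has nonempty interior if $r=0$, or if $\Lambda+h\Z$ is not dense in $\C$.
\end{Theorem}

\begin{proof}
(i) First truncate $F$ and $G$ modulo $Q^2$. We show that the resulting holomorphic map from $(a,\zeta,s,Q)$ to the phase space has invertible differential at $Q=0$, for generic $(\zeta,s)$.

Use as coordinates the zeros $\pm\lambda_0,\dots,\pm\lambda_r$ of $F$ and the zeros $\xi_0,\dots,\xi_{r+1}$ of $G$, the latter with fixed sum. By \eqref{lead}, at $Q=0$ we have $\lambda_0=\xi_0=\zeta-\hh$ and $\lambda_b=a_b$. The remaining $\xi_i$ are the zeros of $P(z)\ov\psi_0(-z)$. By \eqref{int} at the nodes $-a_b$, the vector $s$ is a rational function of the class of $P(z)\ov\psi_0(-z)$ in $\mathbb P^r$. Hence the zeros are generically simple, and $(a,\zeta,s)$ are local coordinates on the hypersurface $\lambda_0=\xi_0$.

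It remains to check transversality. Since $H=O(Q^2)$, we have $\psi(\lambda_0+\hh)=0$ modulo $Q^2$. Therefore
\[
\cG(\lambda_0)=-\rho(\zeta-\hh)\,[2\zeta]\,\ov\psi_0(\zeta-\hh)\mod Q^2 .
\]
Generically this is a nonzero multiple of $Q$, so $\partial_Q(\lambda_0-\xi_0)\ne0$.

(ii) Let $\mathcal A$ be a compact set of positive measure of admissible $a$, with fixed Diophantine constants $\gamma,A$. Let $(\zeta,s)$ range over a small ball. By Lemma~\ref{lem:est}, the coefficients of $Q^k$ in $F$ and $G$ are holomorphic and bounded by $C_1^k$ when $a$ is within distance $c_1k^{-A}$ of $\mathcal A$. By Cauchy's estimate, their Lipschitz constants on $\mathcal A$ are $O(k^AC_1^k)$. So the terms of order at least two have Lipschitz constant $O(\delta)$ in all variables for $|Q|\le\delta$.

By (i), the full map is then bi-Lipschitz on the set $a\in\mathcal A$ near a point $(a^0,\zeta^0,s^0,0)$, where $a^0$ is a density point of $\mathcal A$ and $(\zeta^0,s^0)$ is generic. Its image has positive measure. In the two special cases $\mathcal A$ can be taken to be a ball, and the inverse function theorem applies.
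\end{proof}

\section{Bilinear relations of type $E_8$}\label{s5}

In this section $r=0$. The $E_8$ lattice is generated by the vectors $e_i\pm e_j$ and $\phi=\frac12(1,\dots,1)$. Put
\begin{equation}\label{cT}
\cT(m)=\sum_{k\ge0}Q^kZ_k(m)\Big[\zeta_0-\frac{(m|m)}{2h}+kh\Big].
\end{equation}
Then $\tau_i^\pm=\cT(m\pm he_i)$ and $\ov{\tau_i^-}=\cT(m+h\phi-he_i)$. Here $\kappa$ depends on $m$ only through the length of $\im(m/h)$. So for Diophantine $h$ and small $Q$, the series converges on a tube around $h\R^8$ which is stable under the affine Weyl group.

The Ohta--Ramani--Grammaticos equations \cite{Noumi,ORG} are
\begin{equation}\label{org}
\sum_{\text{cyclic}}\big[(b_2|x)\pm(b_3|x)\big]\,\cT(x+hb_1)\,\cT(x-hb_1)=0 .
\end{equation}
They are imposed for every orthonormal triple $b_1,b_2,b_3$ such that all $b_i\pm b_j$, including $2b_i$, lie in the $E_8$ lattice.

\begin{Theorem}\label{th:E8}
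Every $Z_k$ is $W(E_8)$-invariant, and $\cT$ satisfies all the equations \eqref{org}. It is the only formal series of the form \eqref{cT}, with meromorphic coefficients and the given $Z_0,Z_1$, that satisfies them for all $\zeta_0$.
\end{Theorem}

\begin{proof}
(i) Let $b_1,\dots,b_8$ be an orthonormal basis, let $x$ be generic, and put $x_i=(b_i|x)$. By the three-term identity for $[z]$, the equations \eqref{org} for all triples from this basis say that $\cT(x+hb_i)\cT(x-hb_i)$ are the values at $x_i$ of one function of type $(2,0)$.

By \eqref{FGtau} this holds for two bases. For $b_i=e_i$ and $x=m$, the function is $F(z)$. For $b_i=e_i-\frac12\phi$ and $x=m+\hh\phi$, we have
\[
x+hb_i=m+he_i,\qquad x_i=m_i-c,\qquad c=\tfrac14\big(h+\textstyle\sum_j m_j\big),
\]
and the function is $G(z+c)$.

(ii) We show that the equations for these two bases determine $Z_k$ for $k\ge2$. Suppose that two solutions first differ in order $k$, by $D$. Put $u=\zeta_0-(x|x)/2h-\hh$. For either basis, the quantities
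\[
D(x+hb_i)[u-x_i+kh][u+x_i]+D(x-hb_i)[u+x_i+kh][u-x_i]
\]
are the values $\Phi(u,x_i)$ of a function $\Phi(u,z)$ of type $(2,0)$ in $z$. Interpolation from $i=1,2$ shows that $\Phi$ has type $(2,-kh)$ in $u$. So $\Phi(z,z)/[kh]$ has type $(4,-kh)$, and its value at $x_i$ is $D(x+hb_i)[2x_i]$.

Call these functions $\Phi_1$ and $\Phi_2$ for the two bases in (i). Then
\[
\Phi_1(z)[2z-2c]-\Phi_2(z-c)[2z]
\]
has type $\big(8,\sum m_i+(1-k)h\big)$ and vanishes at $m_1,\dots,m_8$. Since $(k-1)h\notin\Lambda$, it is zero. Hence $\Phi_1$ vanishes at the four half periods. Since $kh\notin\Lambda$, we get $\Phi_1=0$, and so $D=0$.

(iii) The reflection $s_\phi$ exchanges the two bases. Also $Z_0=1$, and
\[
Z_1=\frac1{2[h]^2}\sum_\omega\prod_i\theta_\omega(m_i)
\]
is a multiple of the theta function of the $E_8$ lattice. So (ii) gives $Z_k\circ s_\phi=Z_k$. The weights \eqref{w1} are invariant under permutations and even sign changes of the $m_i$. Together with $s_\phi$ these generate $W(E_8)$.

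Finally, $W(E_8)$ is transitive on lattice vectors of square length $4$, so any triple can be moved to one with $b_1=e_1$. Then $b_2,b_3$ are unit vectors with integer coordinates, and \eqref{org} holds by (i).
\end{proof}

\section{Identification with the elliptic genera}\label{s6}

We return to arbitrary $r$ and put $\epsilon_{1,2}=\frac\epsilon2\pm h$. Let $J$ be a subset of the four points $o$ with $k-|J|=2n\ge0$. Let $z_1,\dots,z_k\in\G$ be the points $\pm u_1,\dots,\pm u_n$ together with those of $J$. Put
\begin{gather*}
I_J=\frac{\prod'_{j<l}[z_j+z_l]\,\prod_{j<l}[z_j+z_l+\epsilon]}{\prod_{j\le l}[z_j+z_l+\frac\epsilon2\pm h]}\ \prod_j\frac{\prod_i[z_j+m_i]}{\prod_b[z_j+\frac\epsilon2\pm a_b]},\\
\mathcal E_k(\epsilon)=\sum_J\frac{(-1)^{k+r|J\cap\{0\}|}}{2^{n+|J|}\,n!}\sum_{u\in(\C/\Lambda)^n}\text{JK-Res}_u\ I_J\,du_1\cdots du_n .
\end{gather*}
The prime omits the $n$ factors that vanish identically. The Jeffrey--Kirwan residues are taken for a fixed generic covector, and the charges are the linear parts of the arguments in the denominator. Up to a factor $\mathrm{const}^k$ and the sign convention for $m_1$, this is the elliptic genus of the $O(k)$ theory of $k$ E-strings \cite{KKLPV} when $r=0$. In general it is the elliptic genus of $k$ strings of the $Sp(r)$ theory with $2r+8$ flavours \cite{KKL}.

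We use two standard properties of the residue \cite{BV,JK}. First, it is invariant under translations and dilations of $u$, and depends linearly on a finite jet of the numerator. Second, let $R$ be rational, with poles on hyperplanes $\ell+\frac12=0$ of real charges $\ell$, and integrable on $i\R^n$. Then the sum of its residues is $\int_{\R^n}R(iy)\,dy$. Here and below each $dy_j$ is divided by $2\pi$. (The Fourier transform of $R$ at a generic covector is the sum of the residues of $R$ times an exponential, and it is continuous at $0$.)

Put $\Delta(y)=\prod_{j<l}(y_j-y_l)$ and $N(y)=\prod_{j<l}\big(1+(y_j-y_l)^2\big)$.

\begin{Lemma}\label{lem:ints}
For $z\in\R^d$ and $d'\in\{d,d-1\}$ we have
\begin{gather}
\int_{\R^{d'}}\frac{\Delta(y)^2\,dy}{\prod_{j,l}\big(\frac14+(y_j-z_l)^2\big)}=\frac{d!}{N(z)},\label{i1}\\
\int_{\R^d}\frac{\Delta(y)^2\,dy}{N(y)\prod_j\big(\frac14+y_j^2\big)}=\frac1{d!},\qquad
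\int_{\R^d}\frac{\Delta(y)^2\,dy}{\prod_{j\le l}\big(\frac14+(y_j+y_l)^2\big)}=\frac1{2^d}.\label{i2}
\end{gather}
Let $n=\lfloor d/2\rfloor$ and $z=(y_1,-y_1,\dots,y_n,-y_n)$, followed by $0$ if $d$ is odd. Then
\begin{equation}\label{i3}
\int_{\R^n}\frac{|\Delta(z)|\,dy}{\prod_j|2y_j|\,\prod_{j\le l}\big(1+i(z_j+z_l)\big)}=\frac{n!}{2^n\,d!}.
\end{equation}
\end{Lemma}

\begin{proof}
In \eqref{i1}, take the residues at distinct points $y_j=z_l+\frac i2$. For $d'=d$ they give $d!/N(z)$. For $d'=d-1$ they give $(d-1)!/N(z)$ times $\sum_l\prod_{j\ne l}\frac{z_l-z_j+i}{z_l-z_j}$, and this sum is $d$.

The average of $\prod_{j<l}\frac{y_j-y_l-i}{y_j-y_l}$ over permutations is $1$. So in the first integral of \eqref{i2} we may replace $\Delta^2/N$ by $\prod_{j<l}\frac{y_j-y_l}{y_j-y_l+i}$. Closing the contours upwards in turn, we meet only the pole $y_j=(j-\frac12)i$, which contributes $1/j$.

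For the last two integrals we use the Schur--de Bruijn formula \cite{dB}
\[
\frac{\Delta(p)}{\prod_{j\le l}(p_j+p_l)}=2^{-d}\int_{0<t_1<\dots<t_d}\det\big(e^{-p_jt_l}\big)\,dt_1\cdots dt_d,\qquad \operatorname{Re}p_j>0 .
\]
With $p_j=\frac14+iy_j$, Plancherel's theorem gives the value $4^{-d}2^d$ in \eqref{i2}. For \eqref{i3} put $p_j=\frac12+iz_j$ and expand the determinant along the $n$ pairs of rows. Each pair gives $\int\sin\big(y(t'-t)\big)\,dy/y=\frac12$ with $t'>t$. The interchange of integrals is allowed because the truncated sine integrals are bounded. The signs add up to $n!$, since the Pfaffian with all entries $1$ above the diagonal equals $1$. The remaining integral over $t$ is $2^d/d!$. The overall sign is fixed by positivity.
\end{proof}

\begin{Theorem}\label{th:genus}
For all $k$ and $r$, we have $\lim_{\epsilon\to0}\mathcal E_k(\epsilon)=Z_k(a,m)$.
\end{Theorem}

\begin{proof}
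(i) \emph{Localization.} For $\omega\in\frac12\Lambda$, the integrand is unchanged if a pair $\pm(\omega+u)\in\C$ is replaced by $\pm(\omega,u)\in\G$. Indeed, the factors linking this pair to other points are unchanged. The factors containing $m$ and $a$ produce $e^{8\eta(\omega)(2u+\omega)}$, and the factors $[2z_j+\frac\epsilon2\pm h]$ cancel it.

The isolated intersections of polar hyperplanes have the form $u^0+\epsilon\nu^0$, with finitely many $u^0$. Every $u^0_j$ lies in $\frac12(\Lambda+h\Z)$ or in $\pm a_b+\Lambda+h\Z$. For otherwise the variables lying in $\pm u_j^0+\Lambda+h\Z$ could be moved together without leaving any hyperplane. So $u^0$ defines a symmetric element $K=\sum_zd_ze^z$ of the group ring $\Z[\G]$, where $d_z$ counts the points $z_j$ at $z$. It is supported on the \emph{sites} $o+\hh\Z$ and $\pm a_b+h\Z$.

At $u=u^0$ and $\epsilon=0$, a bracket not containing $m$ vanishes only if its argument is $0\in\G$. Substituting $u=u^0+\epsilon\nu$ gives
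\[
I_J\,du=\epsilon^{e}\,R(\nu)\,\Phi(\epsilon,\epsilon\nu)\,d\nu .
\]
Here $\Phi$ is holomorphic near $0$, and $R$ is the product of the linear forms coming from the vanishing brackets. Put $q=e^h\in\Z[\G]$, $K_{(2)}=\sum d_ze^{2z}$ and $W=\sum_b(e^{a_b}+e^{-a_b})$. The arguments in the denominator minus those in the numerator, apart from those with $m$ and counting each $du_j$ as a zero argument, are recorded by
\[
\chi=\sum_\mu\chi_\mu e^\mu=\tfrac12\big(q+q^{-1}-2\big)K^2+\tfrac12\big(q+q^{-1}+2\big)K_{(2)}+KW .
\]
Thus $e=-\chi_0$ and $\Phi(0)=\prod_{\mu\ne0}[\mu]^{-\chi_\mu}\prod_{z,i}[z+m_i]^{d_z}$.

(ii) \emph{The order in $\epsilon$.} We have
\[
\big(q^{1/2}-q^{-1/2}\big)K=\sum_{x\in X}n_x\big(e^x-e^{-x}\big),\qquad n_x=d_{x-h/2}-d_{x+h/2}.
\]
The first term of $\chi$ contributes $-\sum n_x^2$ to $\chi_0$. The other two contribute $\sum_o(d_o+d_{o+h/2})+2\sum_bd_{a_b}$, which is the telescoping sum $\sum n_x$. Hence
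\[
e=\sum_{x\in X}n_x(n_x-1)\ge0 .
\]
So the limit exists, and only the $K$ with all $n_x\in\{0,1\}$ contribute. These correspond bijectively to the sets $S=\{x:n_x=1\}$ of charge $0$ and degree $k$.

(iii) \emph{The factor $\Phi(0)$.} The cross terms $e^{x+y}+e^{-x-y}-e^{x-y}-e^{y-x}$ in the first term of $\chi$ give the factors $[x-y]^2/[x+y]^2$ of $V_S$. The rest of $\chi$ is additive when $S$ is split into single nodes of the first kind and pairs of nodes of opposite charge.

For $x=o+j\hh$, the corresponding part of $K$ is $\sum_{l=1}^je^{x-(l-1/2)h}$. Its contribution to $\chi$ is $\sum_{0<|l|\le j}q^l+KW$. With the $m$-factors this gives $2(-1)^jQ^{-j}v(x)$, multiplied by $(-1)^{rj}$ if $o=0$.

For a pair $x\in a_b+\hh+h\Z$ and $y\in-a_b+\hh+h\Z$, put
\[
I=\{-y+\hh,\,-y+\tfrac{3h}2,\dots,x-\hh\},\qquad M=\{-2y,\,-2y+h,\dots,2x\}.
\]
The corresponding part of $K$ is $\sum_{z\in I}(e^z+e^{-z})$. Its contribution to $\chi$ is $\sum_{\mu\in M}(e^\mu+e^{-\mu})+KW-2$. With the $m$-factors this gives
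\[
-\frac{Q^{-2|I|}}{[2x][2y]}\,H_b\prod_{z\in I\setminus\{a_b\}}H(z)=Q^{-|x|-|y|}v(x)v(y).
\]
Let $n_1$ be the number of nodes of the first kind in $S$. We conclude that $\Phi(0)$, multiplied by the sign in $\mathcal E_k$, equals $2^{n_1}Q^{-k}V_S$.

(iv) \emph{The residue of $R$.} It remains to show that the residues of $R$, summed over all $u^0$ giving $K$ and divided by $2^{n+|J|}n!$, equal $2^{-n_1}$. Counting these $u^0$ leaves a factor $1/d_z!$ for each pair of opposite sites $\pm z$, and a factor $1/\big(2^{\lceil d_o/2\rceil}\lfloor d_o/2\rfloor!\big)$ for each site $o$.

The function $R(iy)$ is nonnegative, so we may integrate in any order, and a finite result proves integrability. A pair of opposite sites with variables $y$ contributes $\Delta(y)^2N(y)$. Sites $z$ and $z+h$ that are not opposite, with variables $y$ and $y'$, contribute $\prod\big(\frac14+(y_j-y'_l)^2\big)^{-1}$ together with their opposites.

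The sites form chains with step $h$ issuing from the centres $o$, $o+\hh$ and $a_b$. There is one chain from each centre of the first two types, and there are two from $a_b$. Along a chain the multiplicity drops by $0$ or $1$ at each step. Apply \eqref{i1} repeatedly, starting at the far end. The chain then integrates to $d!/N$, evaluated on the $d$ points at its centre. Note that $d$ is the number of nodes of $S$ belonging to the chain. Three cases remain.
\begin{itemize}
\item At $a_b$ there is the extra factor $\prod_j(\frac14+y_j^2)^{-1}$. The first integral in \eqref{i2} gives the total value $1$.
\item At $o+\hh$ there is the extra factor $\prod_{j\le l}\big(\frac14+(y_j+y_l)^2\big)^{-1}$. The second integral in \eqref{i2} gives $2^{-d}$.
\item At $o$ the factor $\Delta^2N$ is replaced by $|\Delta(z)|\prod_{j<l}\big(1+i(z_j+z_l)\big)/\prod_j|2y_j|$, with $z$ as in \eqref{i3}. Since $N(z)=\prod_{j,l}\big(1+i(z_j+z_l)\big)$, the integral \eqref{i3} gives $2^{-d}$.
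\end{itemize}
The product of these values is $2^{-n_1}$, as required.
\end{proof}

By Proposition~\ref{pr:fourier} and Theorem~\ref{th:genus}, the tau function of the solutions in Theorems~\ref{th:conv} and~\ref{th:gen} is the Fourier series of the self-dual elliptic genera. For $r=0$ this is the formula \eqref{kyiv}, and Theorem~\ref{th:E8} gives the $W(E_8)$-invariance of $\mathcal E_k(0)$ for every $k$.

\begin{thebibliography}{99}\small
\bibitem{Bor} Borodin A., Riemann--Hilbert problem and the discrete Bessel kernel, \emph{Int. Math. Res. Not.} (2000), 467--494.
\bibitem{BV} Brion M., Vergne M., Arrangement of hyperplanes I: Rational functions and Jeffrey--Kirwan residue, \emph{Ann. Sci. \'Ecole Norm. Sup.} \textbf{32} (1999), 715--741.
\bibitem{CLW} Chen J., L\"u Y., Wang X., D-type minimal conformal matter: quantum curves, elliptic Garnier systems, and the 5d descendants, arXiv:2304.04383.
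\bibitem{dB} de Bruijn N.G., On some multiple integrals involving determinants, \emph{J. Indian Math. Soc.} \textbf{19} (1955), 133--151.
\bibitem{GIL} Gamayun O., Iorgov N., Lisovyy O., Conformal field theory of Painlev\'e VI, \emph{J. High Energy Phys.} (2012), no.~10, 038.
\bibitem{Gav} Gavrylenko P., Riemann--Hilbert problems, Fredholm determinants, explicit combinatorial expansions, and connection formulas for the general $q$-Painlev\'e III$_3$ tau functions, arXiv:2501.01419.
\bibitem{ILT} Iorgov N., Lisovyy O., Teschner J., Isomonodromic tau-functions from Liouville conformal blocks, \emph{Comm. Math. Phys.} \textbf{336} (2015), 671--694.
\bibitem{JK} Jeffrey L.C., Kirwan F.C., Localization for nonabelian group actions, \emph{Topology} \textbf{34} (1995), 291--327.
\bibitem{JNS} Jimbo M., Nagoya H., Sakai H., CFT approach to the $q$-Painlev\'e VI equation, \emph{J. Integrable Syst.} \textbf{2} (2017).
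\bibitem{KMNOY} Kajiwara K., Masuda T., Noumi M., Ohta Y., Yamada Y., ${}_{10}E_9$ solution to the elliptic Painlev\'e equation, \emph{J. Phys. A} \textbf{36} (2003), L263--L272.
\bibitem{KKL} Kim J., Kim S., Lee K., Higgsing towards E-strings, arXiv:1510.03128.
\bibitem{KKLPV} Kim J., Kim S., Lee K., Park J., Vafa C., Elliptic genus of E-strings, arXiv:1411.2324.
\bibitem{KW} Kim M., Wang X., Bootstrapping bilinear relations of discrete Painlev\'e systems from 5d gauge theories, arXiv:2608.15756.
\bibitem{MY} Mizoguchi S., Yamada Y., $W(E_{10})$ symmetry, M-theory and Painlev\'e equations, \emph{Phys. Lett. B} \textbf{537} (2002), 130--140.
\bibitem{NZ} Nawata S., Zhu R.-D., Instanton counting and O-vertex, arXiv:2107.03656.
\bibitem{NO} Nekrasov N., Okounkov A., Seiberg--Witten theory and random partitions, arXiv:hep-th/0306238.
\bibitem{NA} Nijhoff F.W., Atkinson J., Elliptic $N$-soliton solutions of ABS lattice equations, \emph{Int. Math. Res. Not.} (2010), 3837--3895.
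\bibitem{Noumi} Noumi M., Remarks on $\tau$-functions for the difference Painlev\'e equations of type $E_8$, arXiv:1604.06869.
\bibitem{ORG} Ohta Y., Ramani A., Grammaticos B., An affine Weyl group approach to the eight-parameter discrete Painlev\'e equation, \emph{J. Phys. A} \textbf{34} (2001), 10523--10532.
\bibitem{OR} Ormerod C.M., Rains E.M., An elliptic Garnier system, arXiv:1607.07831.
\bibitem{Rains} Rains E.M., The noncommutative geometry of elliptic difference equations, arXiv:1607.08876.
\bibitem{Sakai} Sakai H., Rational surfaces associated with affine root systems and geometry of the Painlev\'e equations, \emph{Comm. Math. Phys.} \textbf{220} (2001), 165--229.
\bibitem{Y} Yamada Y., An elliptic Garnier system from interpolation, \emph{SIGMA} \textbf{13} (2017), 069, arXiv:1706.05155.
\end{thebibliography}
\end{document}
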